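\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ext}{\mathrm{E}}
\newcommand{\cdr}{\mathrm{CDR}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{The Word Problem over infinite words beyond $\Z[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Diekert and Myasnikov extended a group $G$ to a group $\Ext(A,G)$ of infinite words with lengths in a discretely ordered abelian group $A$. For $A=\Z[t]$ they proved that all finitely generated subgroups have a decidable Word Problem exactly when $G$ has a decidable Cyclic Membership Problem. We prove this equivalence for every non-Archimedean $A$ whose convex subgroups are well-ordered, and we show that decidability of cyclic membership is inherited, too. For arbitrary $A$ we obtain decidability for all finitely presented subgroups, and for all finitely generated groups of words with cyclically reduced decompositions. For the latter we prove that every finitely generated group acting freely and without inversions on a $\Lambda$-tree is finitely presented, as conjectured by Kharlampovich, Myasnikov, and Serbin.
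\end{abstract}

\section{Introduction}

This paper studies the Word Problem in groups of non-Archimedean words. Such a word is a mapping from an interval $[1,\alpha]$ of a discretely ordered abelian group $A$ to an alphabet. We ask how far decidability depends on the choice of $A$.

The subject comes from the problem of Alperin and Bass \cite{AB} to describe the finitely generated \emph{$\Lambda$-free} groups. These are the groups acting freely and without inversions on a $\Lambda$-tree, where $\Lambda$ is an ordered abelian group. Rips' Theorem settles the case $\Lambda=\R$, see \cite{GLP}. Guirardel \cite{Gui04} treated the lexicographically ordered groups $\R^n$ and proved that finitely generated $\R^n$-free groups are finitely presented. Kharlampovich, Myasnikov, and Serbin \cite{KMS09,KMS13} proved that finitely presented $\Lambda$-free groups are $\R^n$-free, and they conjectured that finite generation suffices. The link to words is the partial monoid $\cdr(A,\Sigma)$ of Myasnikov, Remeslennikov, and Serbin \cite{MRS}. Its subgroups are $A$-free, and by Chiswell \cite{Chi05} every $\Lambda$-free group arises in this way.

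Diekert and Myasnikov \cite{DM} defined a group $\Ext(A,G)$ which contains a given group $G$ and, for $G=F(\Sigma)$, contains $\cdr(A,\Sigma)$. They work with the lexicographic sums $A=\bigoplus_{i\in\Omega}\Z$ over sets $\Omega$ of ordinals. Their decidability theorem is restricted to $A=\Z[t]$: for finitely generated $G$, all finitely generated subgroups of $\Ext(\Z[t],G)$ have a decidable Word Problem if and only if, for each $v\in G$, the Cyclic Membership Problem ``$u\in\langle v\rangle$?'' is decidable. The proof uses that the proper convex subgroups of $\Z[t]$ are finitely generated and that their successive quotients are cyclic.

Our first main result needs neither property. Call an ordered abelian group \emph{well-founded} if it has no infinite descending chain of convex subgroups. Corollary~\ref{cor:main} establishes the equivalence for every well-founded non-Archimedean $A$. This includes all the sums $\bigoplus_{i\in\Omega}\Z$ of \cite{DM}, all discrete orders on $\Z^n$, and groups such as $\Z\times\R^n$. The conclusion is stronger as well, since we decide cyclic membership in the subgroups. The result rests on Theorem~\ref{thm:structure}, which decomposes every finitely generated subgroup along virtually polycyclic groups. The main difficulty is to show that the groups of periods occurring in such a subgroup are finitely generated.

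Our second main result makes no assumption on the order. By Theorem~\ref{thm:free}, the lengths in an $r$-generated $\Lambda$-free group span a group of rational rank at most $3r-1$, and this bound is sharp. The conjecture of Kharlampovich, Myasnikov, and Serbin follows. So does decidability of the Word Problem in all finitely generated subgroups of $\cdr(A,\Sigma)$, for every $A$. In addition, Corollary~\ref{cor:fp} treats the finitely presented subgroups of $\Ext(A,G)$ for every $A$. We do not know whether the equivalence for all finitely generated subgroups of $\Ext(A,G)$ holds when $A$ is not well-founded.

The proofs use actions on real trees. The confluence argument in Section~\ref{sec:words} and the necessity of cyclic membership are adapted from \cite{DM}. Lemma~\ref{lem:plain} builds on Guirardel's extension of Scott's Lemma \cite{Gui08} and on Dunwoody's folding sequences \cite{Dun}; see \cite{Fio} for related recent work. The index and the count modulo $2$ in the last section extend the method which Gaboriau and Levitt \cite{GL} devised for free groups acting on $\R$-trees. As in \cite{DM}, an algorithm may depend on the subgroup under consideration.

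\section{Preliminaries on trees}

\subsection{Known results}

Arcs in $\R$-trees are compact and non-degenerate. If $V$ acts on the tree, then $V_I$ is the pointwise stabilizer of the arc $I$. Two arcs \emph{overlap} if they share an arc. Inversions of simplicial edges are removed by subdivision. The facts in the next three paragraphs are in \cite[Section~1]{Gui08}.

A group $V$ is \emph{finitely generated relative to} $B_1,\dots,B_m$ if these subgroups and a finite set generate it. Suppose that $V$ acts on a simplicial tree and that each $B_i$ is assigned to a vertex which it fixes. Then these vertices lie in an invariant subtree with finite quotient. Each vertex group is finitely generated relative to the incident edge groups and the conjugates of the $B_i$ assigned to it.

A family of closed non-degenerate subtrees is \emph{transverse} if no two members share an arc. It is a \emph{transverse covering} if, moreover, each arc is covered by finitely many members. Its \emph{skeleton} is the simplicial tree whose vertices are the members and the points lying in several members, with edges given by incidence. A group fixing a point fixes a vertex of the skeleton. Minimality of an action passes to the skeleton, and to the tree obtained by collapsing some orbits of members.

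A faithful action is of \emph{Seifert type} if it is dual to an arational measured foliation on a compact $2$-orbifold. It is \emph{axial} if it is an action of a finitely generated group on a line with dense orbits. In both cases point stabilizers are virtually cyclic. Moreover, any two translates of an arc are joined by a finite sequence of translates in which neighbours overlap, and such a subtree lies in a single member of any invariant transverse covering.

\begin{theorem}[Sela \cite{Sela}; relative form of the Main Theorem of \cite{Gui08}]\label{thm:sela}
Let $V$ act minimally on a non-degenerate $\R$-tree with trivial arc stabilizers. Assume that $V$ is finitely generated relative to finitely many subgroups with fixed points, and has no free splitting relative to them. Then the tree has an invariant transverse covering by subtrees on which their stabilizers act with Seifert or axial type.
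\end{theorem}

The simplicial parts allowed in \cite{Gui08} do not occur here, since an edge would give a free splitting.

\begin{theorem}[Imanishi, see {\cite[Theorem 3.1]{GLP}}]\label{thm:imanishi}
Let $D$ be a finite union of compact real intervals, with a finite symmetric set of isometries between closed subintervals. There is a finite set $D_0$ such that each component of $D\setminus D_0$ is of one of two types.
\begin{enumerate}[1.]
\item \emph{Finite type}: each isometry whose domain meets the component maps all of it onto a component of finite type.
\item \emph{Minimal type}: the orbit of each of its points is dense in it, even if the isometries are restricted to the interiors of their domains.
\end{enumerate}
\end{theorem}

A group $V$ is \emph{finitely presented relative to} subgroups $N_1,\dots,N_k$ if the inclusions extend to an epimorphism $F*N_1*\dots*N_k\to V$, where $F$ is free of finite rank and the kernel is the normal closure of a finite set.

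\begin{theorem}[Osin {\cite[Theorem 1.1]{Osin}}]\label{thm:osin}
If a finitely generated group is finitely presented relative to $N_1,\dots,N_k$, then each $N_i$ is finitely generated.
\end{theorem}

\subsection{Splittings under a chain condition}

Let $V$ act on an $\R$-tree $T$ with an invariant transverse family $\cZ$, possibly empty. An arc is \emph{exposed} if it lies in no member of $\cZ$. It is \emph{admissible} if the stabilizers of its exposed subarcs are finitely generated abelian and become constant along every nested sequence of such subarcs. The \emph{chain condition} says that every arc is a finite union of admissible arcs. It passes to subgroups. An admissible arc is \emph{plain} if it is not exposed, or if all its subarcs are exposed and have the same stabilizer.

A \emph{mark} is a pair $(B,Z)$, where $Z$ is a point or a member of $\cZ$ and $B\le V$ preserves $Z$. A \emph{marked group} has finitely many marks and is finitely generated relative to them. A \emph{splitting} of it is a decomposition as a finite graph of groups with two properties. Each mark is assigned, after conjugation, to a vertex group containing it. Each edge group either is finitely generated, or preserves a member of $\cZ$ and is added with this member as a mark at both ends. The vertex groups are again marked groups.

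\begin{lemma}\label{lem:plain}
Assume the chain condition. Finitely many splittings over stabilizers of exposed admissible arcs reduce a marked group to marked groups with the following property. There is an invariant subtree which contains the subtrees of all marks and in which every arc is a finite union of plain arcs.
\end{lemma}

\begin{proof}
Plain arcs have \emph{depth} $0$. The depth of any other admissible arc $I$ is the least positive ordinal exceeding the depths of all exposed subarcs $J$ with $V_J\ne V_I$. Depth does not increase when we pass to a subarc or to a subgroup, and every arc contains a plain arc.

By relative finite generation, the translates of a finite tree and of the subtrees of the marks form a subtree. For some $\alpha$, its arcs are finite unions of arcs of depth at most $\alpha$. We use induction on $\alpha$ and may assume $\alpha>0$. Call an arc \emph{good} if it is a finite union of arcs of depth less than $\alpha$. Being joined by a good arc partitions $T$ into \emph{good subtrees}.

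A \emph{model} is a connected $V$-graph $\cG$ with finite quotient and the following equivariant data. Each vertex $v$ has a good subtree $T_v$. Each edge $e$ has an arc $I_e$ of depth $\alpha$ which is not good, joins the subtrees of its endpoints, and satisfies $V_e=V_{I_e}$. Each mark $(B,Z)$ has a vertex $v$ fixed by $B$ with $Z\subseteq T_v$. Subdividing the finite tree above gives a model. Call a vertex \emph{thick} if its group properly contains an incident edge group. Choose a model minimizing
\[
\kappa=2\,b_1(\cG/V)+\#\{\text{orbits of thick vertices}\}.
\]
It suffices to show that $\cG$ is a tree, for then the induction applies to the action of $V_v$ on $T_v$.

We examine three equivariant moves. Subdividing an edge does not change $\kappa$. Next, collapse an edge $e$ with endpoints $v,w$. If these lie in one orbit, then $b_1$ drops and at most one thick orbit appears. If they lie in different orbits and $V_v\ne V_e\ne V_w$, then the number of thick orbits drops. In the remaining case we collapse disjoint stars. This is a homotopy equivalence, and the new vertex is thick only if $v$ or $w$ was. Finally, fold two edges in different orbits with the same origin and the same oriented arc. Their groups are equal. So the fold amounts to sliding one along the other, which changes neither $\kappa$ nor the homotopy type, and then collapsing it. Thus no move increases $\kappa$, and a move preserving $\kappa$ is a homotopy equivalence.

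Let $c$ be a closed edge path in $\cG$. Join the arcs of consecutive edges inside the $T_v$. The resulting closed path in $T$ can be subdivided into arcs which cancel in pairs without crossings. Let $D$ be the disjoint union of one arc $I_e$ for each orbit of edges and of the joining arcs. The cancelling pairs define finitely many partial isometries of $D$, all induced by elements of $V$. Apply Theorem~\ref{thm:imanishi}.

The closure of a component of minimal type is good. Indeed, the component contains a plain arc, so by density each of its points has a good neighbourhood. The one-sided germ at an endpoint has an infinite orbit, since otherwise nearby points would have finite orbits. It is therefore equivalent to a germ at a point of some component of minimal type, and is good as well. Compactness gives the claim.

Subdivide $\cG$ at $D_0$ and at the midpoints of the components of finite type, and collapse the good edges. The remaining edges of $c$ are halves of components of finite type, and they cancel in pairs without crossings. An innermost pair consists of two edges with the same origin and the same oriented arc. No composition of our isometries reverses a half of a component. Hence, if the two edges lie in one orbit, they differ by an element fixing their arc, so they are equal. Otherwise we fold them. Repeating this makes $c$ null-homotopic in a new model. By minimality all moves were homotopy equivalences. So $c$ is null-homotopic in $\cG$.
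\end{proof}

A \emph{piece} is a subgroup acting on a subtree with a finitely generated abelian kernel, such that the action of the quotient is of Seifert type or axial.

\begin{proposition}\label{prop:split}
Assume the chain condition. Finitely many splittings reduce a marked group to marked groups $W$ of the following kinds.
\begin{enumerate}[(a)]
\item $W$ fixes a point which lies in the subtrees of all its marks.
\item $W$ preserves a member of $\cZ$ which is the subtree of all its marks.
\item $W$ is a piece and has no marks.
\end{enumerate}
Each unmarked edge group fixes an arc or is a point stabilizer in a piece.
\end{proposition}

\begin{proof}
We may assume that $T$ is a subtree as in Lemma~\ref{lem:plain}. Overlapping generates an equivalence relation on exposed plain arcs. The closure of the union of a class is a subtree $X$ all of whose arcs have the same stabilizer $K$. These subtrees and the members of $\cZ$ form a transverse covering. Add the points of the marks to its skeleton as vertices, and pass to a finite graph of groups. We mark the edges at the vertices $Z\in\cZ$. These vertices are then of kind (b), and the points are of kind (a).

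The group $V_X/K$ is finitely generated relative to the images of the incident edge groups. Take a relative Grushko decomposition and apply Theorem~\ref{thm:sela} to the factors without a fixed point. This refines the vertex $X$ to a finite graph of groups. Its vertex groups are pieces or fix a point of $X$, and its edge groups are $K$ or point stabilizers in pieces. Consider an old edge from a point $p$ to $X$. Its group is $K$, or it is a point stabilizer in a piece, or else the edge now ends at a vertex whose group has $p$ as its only fixed point in $X$. Collapsing the edges of the last type gives the result.
\end{proof}

\section{Non-Archimedean words}\label{sec:words}

\subsection{The groups $E_L$}

Let $G$ be generated by $\Gamma=\Gamma^{-1}$ with $1\notin\Gamma$. Let $A$ be an ordered abelian group with a least positive element. This element generates a convex subgroup $\Z$, and we put $\Lambda=A/\Z$. A \emph{word} is a mapping $u:[1,\alpha]\to\Gamma$, and $\|u\|$ is the image of $\alpha$ in $\Lambda$. Words are multiplied by concatenation, and $\ov u$ is the formal inverse. A word is \emph{$G$-reduced} if no non-empty finite factor represents $1$ in $G$. Let $R^*$ be the monoid generated by the $G$-reduced words. Then $\Ext(A,G)$ is the quotient of $R^*$ by the relations of $G$ and the relations $u\ov u=1$. This agrees with the definition in \cite{DM}, because $R^*$ is closed under taking factors.

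Let $M$ be the quotient of $R^*$ by the relations of $G$ alone. Finitely many applications of these relations take place in finitely many finite intervals. So $u=v$ in $M$ if and only if
\begin{equation}\label{eq:windows}
u=f_0x_1f_1\cdots x_nf_n,\qquad v=g_0x_1g_1\cdots x_ng_n,
\end{equation}
where the $x_i$ are infinite and $f_i,g_i$ are finite words which are equal in $G$. We call the $f_i,g_i$ \emph{windows}. They may be enlarged by any finite amount.

For a subgroup $L\le\Lambda$, let $M_L\le M$ be generated by the $G$-reduced words $u$ with $\|u\|\in L$. Let $E_L$ be the group obtained from $M_L$ by imposing $u\ov u=1$. Then $E_\Lambda=\Ext(A,G)$, and this is the direct limit of the $E_L$ with $L$ finitely generated. An element $u\in M_L$ has a prefix in $M_L$ of every length in $[0,\|u\|]\cap L$.

\begin{lemma}\label{lem:levi}
If $pq=p'q'$ in $M$ and $\|p\|=\|p'\|$, then $p'=pg$ and $q=gq'$ for some $g\in G$. The monoid $M$ is cancellative.
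\end{lemma}

\begin{proof}
For the first claim, enlarge or add a window in \eqref{eq:windows} so that it contains both points of division. For the second it now suffices, by symmetry, to show that $gu=u$ implies $g=1$ when $u$ is $G$-reduced. The last windows of $gu$ and $u$ are suffixes of $u$ which are equal in $G$. As $u$ is $G$-reduced, they are equal words. Continuing from right to left we reach the first windows and obtain $g=1$.
\end{proof}

An element of $M_L$ is \emph{taut} if it has no factor $w\ov w$ in $M_L$ with $\|w\|>0$. By \eqref{eq:windows}, $G$-reduced words are taut.

\begin{proposition}\label{prop:confluent}
The rules $u\ov u\to1$, for taut $u$, are confluent on $M_L$. Hence distinct taut elements are distinct in $E_L$, and $G$ embeds in $E_L$.
\end{proposition}

\begin{proof}
Let $pu\ov uq=p'v\ov vq'$ with $\|u\|,\|v\|>0$. We use Lemma~\ref{lem:levi} throughout. If $\|pu\|=\|p'v\|$, we may assume $v=yu$, $p=p'y$, and $q=\ov yq'$. Then $pq\to p'q'$. Suppose $\|pu\|<\|p'v\|$. Disjoint deletions commute, so let the two factors overlap. Since $u$ and $v$ are taut, neither centre is interior to the other factor. Thus $u=xy$, $v=\ov xz$, $p'=pxy\ov y$, and $q=z\ov zxq'$. Both $pq$ and $p'q'$ reduce to $pxq'$ in at most one step. So the system is strongly confluent.
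\end{proof}

\subsection{Segments, walls, and blocks}

We fix $L$. The group $E_L$ acts on the set $Y=E_L/G$ of \emph{points}. For $g\in E_L$ and $u\in M_L$, the points $gpG$, where $p$ runs through the prefixes of $u$, form a \emph{path} of length $\|u\|$. It is a \emph{segment} if $u$ is taut. Every path is a finite concatenation of segments. Proposition~\ref{prop:confluent} has two consequences.
\begin{itemize}
\item A segment is injective and is determined by its endpoints. We write it as $[x,y]$.
\item A closed path can be contracted by finitely many deletions of backtracks $\sigma\ov\sigma$. So it can be subdivided into segments which cancel in pairs without crossings, and it factors through a finite tree. We call this \emph{folding} the path.
\end{itemize}
Two points need not be joined by a segment.

A \emph{cut} of a segment is a partition into a non-empty initial and a non-empty final part. A subsegment \emph{straddles} the cut if it meets both parts. Cuts of two segments are equivalent if they agree on a common straddling subsegment. The classes are called \emph{walls}. A segment crosses a wall at most once. By folding, a closed path crosses it an even number of times. So a wall divides $Y$ into two sides. By the stabilizer of a wall we mean the group preserving the wall and each of its sides.

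Let $C\le L$ be convex. A \emph{$C$-block} consists of all points which can be reached from a given point by a path with length in $C$. By confluence $E_C$ embeds in $E_L$, and the $C$-blocks are the translates of $E_C/G$. A \emph{$C$-wall} is a wall with no straddling segment of length in $C$. A path enters or leaves a block $b$ finitely often, each time through a $C$-wall. These walls are the \emph{boundary walls} of $b$. Looking at the last exit of a path, we see that each point outside $b$ lies behind exactly one boundary wall. For $C=0$ the blocks are points, and their boundary walls are called \emph{directions}.

An element $h$ of the stabilizer of a wall shifts a straddling subsegment by some $\delta(h)\in L$. This shift preserves the cut. So $\delta(h)\in C$ for a $C$-wall.

\begin{lemma}\label{lem:wall}
The stabilizer of a wall embeds in $A$, and the kernel of $\delta$ is cyclic. If $a\ne1$ fixes a segment pointwise, then $\langle a\rangle$ has uniformly bounded index in the pointwise stabilizers of its non-degenerate subsegments.
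\end{lemma}

\begin{proof}
Let the segment $\sigma$ be given by $g$ and a word $u$. For positions $\alpha$ over $L$ put $\tilde\sigma(\alpha)=g\,u[1,\alpha]\in E_L$. Suppose that $h$ shifts a subsegment along $\sigma$. The words of this subsegment and of its image agree in $M$, up to elements of $G$ at the ends. By \eqref{eq:windows}, the positions outside the windows form finitely many intervals, on each of which
\begin{equation}\label{eq:shift}
h\,\tilde\sigma(\alpha)=\tilde\sigma(\alpha+\eps)
\end{equation}
for a constant $\eps\in A$. If $h$ stabilizes a wall of $\sigma$, let $\eps(h)$ be the constant valid just before the cut. It is well defined, since there $u$ is $G$-reduced and $\tilde\sigma$ is injective. It is a homomorphism lifting $\delta$, and it is injective because $E_L$ acts freely on itself. In particular $\ker\delta$ embeds in $\Z$. For the last claim, note that $\eps(a)$ takes only finitely many values on the walls of the segment.
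\end{proof}

Thus stabilizers of directions are cyclic. A group which fixes a point $x$ and stabilizes a wall is cyclic, too, since it stabilizes the direction at $x$ leading to the wall.

\subsection{Trees of words}\label{sec:trees}

Suppose that $L$ has a largest proper convex subgroup $C$. Embed $L/C$ in $\R$, so that every path has a \emph{real length}. Let $d(x,y)$ be the infimum of the real lengths of paths from $x$ to $y$. Folding a quadrilateral shows that $d$ satisfies the four-point condition. Folding a segment against another path shows that segments are geodesic. Hence $Y$ spans an $\R$-tree $T$ with an action of $E_L$, see \cite{Chi01}. The \emph{image} of a segment is the geodesic between the images of its endpoints. Each arc of $T$ is covered by finitely many such images.

\begin{lemma}\label{lem:overlap}
If the images of two segments share an arc $J$, then over each compact part of the interior of $J$ they have a common subsegment.
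\end{lemma}

\begin{proof}
Join the segments near both ends of $J$ by paths of very small real length, and fold. (If $L/C$ is cyclic, first enlarge $J$ to whole edges and use paths of real length $0$.) A segment does not cancel against itself. So the two segments cancel against each other, except for parts of very small total length. They have common points near both ends, and they agree in between.
\end{proof}

If $L/C$ is cyclic, then $T$ is simplicial. Its vertices are the $C$-blocks and its edges are the $C$-walls. If $L/C$ is dense, then each $C$-wall is located at a point $p\in T$, and a segment crosses at most two walls located at $p$. Call two points of $Y$ equivalent if they are joined by a path crossing none of these walls. The classes are the $C$-blocks over $p$ and the preimages of the directions of $T$ at $p$. They are the vertices of a connected graph $S_p$ whose edges are the $C$-walls at $p$. Every edge separates, so $S_p$ is a tree.

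A \emph{basic arc} is a subarc of an edge in one of these simplicial trees or, in the dense case, a subarc of the image of a segment in $T$. In the first case its stabilizer is that of a wall. In the second case, by Lemma~\ref{lem:overlap}, its stabilizer shifts the segment over the interior of the arc. It thus stabilizes all $C$-walls located there, with the same homomorphism $\delta$. So stabilizers of basic arcs, and of directions of $T$, are abelian and carry $\delta$.

In the dense case we call a direction of $T$ \emph{wild} if the kernel of $\delta$ on its stabilizer is not cyclic. This can happen when infinitely many windows accumulate at its base point.

\begin{lemma}\label{lem:wild}
On the stabilizer of a wild direction at $p$ we have $\delta=0$, and the adjacent edges of $S_p$ have trivial stabilizers. Along a nested sequence of basic arcs containing no wild direction, the kernels of $\delta$ become constant.
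\end{lemma}

\begin{proof}
For a direction at $p$, the kernel is an increasing union of cyclic groups. It is cyclic as soon as it contains some $a\ne1$ for which $\eps(a)$ stays bounded near $p$. This is the case if $a$ stabilizes an adjacent wall. It is also the case if the stabilizer contains $z$ with $\delta(z)\ne0$. To see this, read \eqref{eq:shift} in $E_\Lambda$, where all positions are available. A power of $z$ carries any coset of $\Z$ to one containing no window of $a$. As $z$ commutes with $a$, the value $\eps(a)$ is the same on both sides of every window. This proves the first claim.

Now let $J_1\supseteq J_2\supseteq\cdots$ have non-trivial kernels. If some $J_n$ lies in the interior of $J_1$, then Lemma~\ref{lem:wall} applies. Otherwise all $J_n$ contain a common direction at an endpoint of $J_1$, and the kernels lie in one cyclic group.
\end{proof}

\section{Periods}

An \emph{axis} of $z\in E_L$ is an invariant increasing union of segments along which $z$ acts as a non-trivial translation. A \emph{period} is a pair $(z,x)$ with $x$ on an axis of $z$. Its \emph{size} is the length of $[x,zx]$, and its \emph{degree} is the convex subgroup generated by the size. Its \emph{line} is the smallest axis of $z$ through $x$. There are two moves:
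\begin{itemize}
\item a \emph{slide} $(z,x)\to(z,y)$, if $x$ and $y$ lie on one axis of $z$;
\item a \emph{switch} $(z,x)\to(z',x)$, if $x$ lies on a common axis of $z$ and $z'$.
\end{itemize}
A finite sequence of moves is a \emph{chain}. It traces a path in $Y$. The classes of periods joined by chains are the \emph{components}. A component \emph{crosses} the walls crossed by its chains. A \emph{chart} of a period is an isometric embedding of its line in $L$. It extends uniquely to each axis containing the line, so chains transport charts. When a convex subgroup $C$ is given, we call a period \emph{small} if its size lies in $C$, and \emph{large} otherwise.

\begin{lemma}\label{lem:switch}
If axes of two small periods contain a common segment $\sigma$ which straddles a $C$-wall, then $\sigma$ lies on a common axis of the two elements.
\end{lemma}

\begin{proof}
The elements $z,z'$ stabilize the wall, so they commute. Let $z$ have the larger size. Then $\bigcup_n z^n\sigma$ is an axis of both.
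\end{proof}

\begin{proposition}\label{prop:component}
Let $\cC$ be a component, $C\le L$ a convex subgroup, and $b$ a $C$-block.
\begin{enumerate}[1.]
\item Closed chains transport charts trivially. Hence the stabilizer of $\cC$ has a homomorphism $\lambda$ to $L\rtimes\{\pm1\}$, given by its action on charts.
\item Two periods of $\cC$ in $b$ are joined by a chain inside $b$.
\item Suppose that $\cC$ has small periods in $b$. They form a single component of $b$, where $b$ is identified with $E_C/G$. Every boundary wall of $b$ crossed by $\cC$ is crossed by an axis of one of them.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two operations on chains.

\emph{Shortcutting.} Let all sizes lie in a convex subgroup $D$, and let both ends lie in one $D$-block. Close the path inside this block and fold it. By Lemma~\ref{lem:switch} we can insert switches at both ends of each cancelling pair whose length is not in $D$. This cuts the chain into a chain with the same ends inside the given block, closed chains inside single blocks, and closed chains going back and forth on one axis. Those of the last kind transport charts trivially.

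\emph{Lowering.} Let $D$ be the largest degree in the chain, and let the chain lie in a $D$-block. Consecutive periods of degree $D$ have the same line $\ell$. If such a run has a neighbour $(z,x)$ of smaller degree, then $\ell$ is an axis of $z$. So we can replace the run by a slide of $z$ along $\ell$ and a switch, without changing the transport. This removes degree $D$ except possibly at the ends of the chain, unless all periods of the chain have the same line.

Alternating these operations proves 1 by induction on the number of degrees. For 2 we remove the degrees larger than $C$ in the same way, and finally shortcut with $D=C$. If at some stage all periods have the same line, a single slide and a switch suffice.

For 3, follow a chain inside $b$ from a small period. We claim that every small period on it lies in the same component of $b$. We also claim that for every large period, some segment of its line which passes completely through $b$ lies on an axis of such a small period. This holds after a switch from small to large. It is preserved by slides inside $b$ and by switches between large periods. At a switch from large to small we use Lemma~\ref{lem:switch}. By 2, the claims cover all periods of $\cC$ in $b$, and 3 follows.
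\end{proof}

Suppose that the stabilizer $P$ of a wall contains $z$ with $\delta(z)\ne0$. Then $z$ has an axis across the wall. Each $h\in P$ sends a period $(z,x)$ near the wall to $(z,hx)$, which is a slide. Therefore
\begin{equation}\label{eq:lambda}
P\text{ preserves the component of }(z,x),\text{ and }\lambda=\pm\delta\text{ on }P.
\end{equation}

Now let $C$ be the largest proper convex subgroup of $L$. If a component has a small period, then by the argument for lowering each of its axes is an axis of one of its small periods. Otherwise all its periods have the same line $\ell$, and the translations induced on $\ell$ by its stabilizer embed in $\R$. We call such a component \emph{discrete} or a \emph{dense line}, according as they form a cyclic group or not. The stabilizer of a discrete component is virtually polycyclic.

\begin{lemma}\label{lem:transverse}
An element which fixes pointwise a subsegment of positive real length of a dense line fixes the whole line. Distinct non-discrete components cross no common $C$-wall.
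\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wall}, a dense line $\ell$ contains a segment of positive real length whose pointwise stabilizer does not grow on subsegments of positive real length. Its translates by tiny amounts overlap and cover $\ell$. This gives the first claim.

Next let $g$ shift a segment $\sigma\subseteq\ell$ of positive real length along $\ell$, and let $y$ be a tiny translation of $\ell$. Then $gy$ and $yg$ agree on a part of $\sigma$ of positive real length, hence on $\ell$. Since the $y^n\sigma$ cover $\ell$, the element $g$ translates all of $\ell$. A non-discrete component sharing a $C$-wall with $\ell$ has a period with such an element $g$, so it is the component of $\ell$. For two components with small periods we use Lemma~\ref{lem:switch}.
\end{proof}

\section{Finitely generated subgroups of $\Ext(A,G)$}

A \emph{labelled group} is a subgroup $V\le E_L$ with finitely many pairs $(B,\cC)$, such that $B\le V$ preserves the component $\cC$ and $V$ is finitely generated relative to the groups $B$. We call $\cC$ the \emph{label} of $B$. In each tree of Section~\ref{sec:trees}, the chains of a component sweep out a subtree, its \emph{image}. By Lemmas~\ref{lem:overlap} and~\ref{lem:transverse}, the closures of the non-degenerate images of non-discrete components form a transverse family $\cZ$. So non-discrete labels define marks. Conversely, a mark on a member of $\cZ$ determines a label.

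We first dispose of wild directions.

\begin{lemma}\label{lem:tame}
Let $L/C$ be dense and let $V$ be a labelled group without discrete labels. Finitely many splittings with trivial edge groups reduce $V$ to labelled groups, each having an invariant subtree of $T$ which contains the images of its labels and contains no wild direction.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:wild} and~\ref{lem:transverse}, the image of a non-discrete component contains no wild direction. Consider the arcs which lie in such an image or have non-trivial stabilizer in $E_L$. None of them contains a wild direction at an interior point, since an element fixing two vertices of $S_p$ fixes the edges between them. Group these arcs into the classes generated by overlapping, and let $\cZ^+$ consist of the closures of the unions of the classes. This family is transverse, and every wild direction lies in a member and is based at an endpoint of it.

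Arcs exposed for $\cZ^+$ have trivial stabilizers. By Lemma~\ref{lem:plain} for $\cZ^+$, we may therefore assume that $V$ has an invariant subtree $T_0$ containing the images of the labels, in which each arc contains only finitely many wild directions.

At each $p\in T_0$, collapse all edges of $S_p$ which are not adjacent to a wild direction of $T_0$. Replace $p$ by the resulting tree, attaching each direction at its vertex. A basic arc passes through $S_p$ only along edges adjacent to its own two directions. So each arc picks up finitely many new edges. The new edges are thus dual to a simplicial $V$-tree, whose edge stabilizers are trivial by Lemma~\ref{lem:wild}. No label crosses one of them. Each vertex of the dual tree corresponds to a subtree of $T_0$ in which wild directions are based only at endpoints. We delete these endpoints.
\end{proof}

\begin{proposition}\label{prop:relfp}
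Let $L$ be well-founded. A labelled group $V$ is finitely presented relative to a finite family of subgroups, each carrying at most one label which it preserves, such that every given pair $(B,\cC)$ can be conjugated into a member with the same label.
\end{proposition}

\begin{proof}
If there are no labels, or if all labels equal one component preserved by $V$, we take the family $\{V\}$. A finitely generated $B$ may be ignored: it can be added to the family afterwards, with one relation for each generator.

The assertion passes from the vertex groups of a splitting to the whole group. Indeed, combine their relative presentations. Finitely generated edge groups add finitely many relations. A labelled edge group adds relations saying that an element $t$ conjugates a subgroup of a member $N'$ into a member $N$, where $t$ carries the label of $N'$ to that of $N$. If $N$ and $N'$ are different members, replace both by $\langle N,tN't^{-1}\rangle$. Otherwise replace $N$ by $\langle N,t\rangle$, and add one relation expressing $t$. The new member preserves the label, and the relations of the edge hold in it.

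We use induction on the well-ordered chain of convex subgroups. For $L=0$ there are no labels.

\emph{Suppose that $L$ has a largest proper convex subgroup $C$.} Groups with discrete labels are finitely generated, so we drop them. In the dense case we apply Lemma~\ref{lem:tame} and restrict to the subtree it provides. A basic arc whose stabilizer has $\delta\ne0$ lies in a member of $\cZ$. So exposed basic arcs have cyclic stabilizers, and the chain condition holds by Lemma~\ref{lem:wild}. Apply Proposition~\ref{prop:split}. Kinds (b) and (c) are covered by the first paragraph.

In the dense case, a group of kind (a) fixes a point $p$ in the closure of the image of each of its labels. We apply Proposition~\ref{prop:split} again, to $S_p$. In both cases we are left with a group $W$ fixing a point of a simplicial tree which lies in the images of all labels. Suppose that this point is interior to an edge or is a direction at $p$. Then all labels, and their $W$-translates, pairwise cross common $C$-walls. So there is at most one label, and $W$ preserves it.

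Otherwise $W$ preserves a $C$-block $b$ which meets all labels. A subgroup preserving $b$ and a dense line through $b$ is virtually cyclic and can be ignored. Every other label determines a component of $b$ by Proposition~\ref{prop:component}. The induction hypothesis applies to $W$, and each component of $b$ lies in a unique component of $Y$.

\emph{Suppose that $L$ is the union of its proper convex subgroups.} Choose a proper convex $C$ such that $E_C$ contains a finite relative generating set, and such that every label $\cC_i$ has a small period in $b=E_C/G$. Form the graph with vertices $gb$ and $g\cC_i$ and edges $\{gb,g\cC_i\}$, for $g\in V$. It is connected and has finite quotient. We claim that it is a tree.

Let $b_1,\mathcal D_1,\dots,b_k,\mathcal D_k$ be an embedded cycle. Join $b_j$ to $b_{j+1}$ by a chain in $\mathcal D_j$, and close up inside the blocks. Fold this path and collapse the edges with length in $C$. The $b_j$ give distinct vertices of a finite tree. Choose $b_j$ at a leaf of their convex hull. The edge of the hull at this leaf is traversed by the chains in both $\mathcal D_{j-1}$ and $\mathcal D_j$. So these components cross the same boundary wall of $b_j$. By Proposition~\ref{prop:component} and Lemma~\ref{lem:switch} they are equal, a contradiction.

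Label each edge group of this tree by its component. The stabilizers of the $\cC_i$ are covered by the first paragraph. The stabilizer of $b$ is covered by Proposition~\ref{prop:component} and induction.
\end{proof}

\begin{corollary}\label{cor:periods}
Let $L$ be well-founded and $H\le E_L$ finitely generated. Then the stabilizer in $H$ of every component is finitely generated.
\end{corollary}

\begin{proof}
Take this stabilizer as the only labelled subgroup. Up to conjugation it is a member of the family in Proposition~\ref{prop:relfp}. Apply Theorem~\ref{thm:osin}.
\end{proof}

A subgroup of $E_L$ is \emph{thin} if it is virtually polycyclic and meets each conjugate of $G$ in a virtually cyclic group. The second condition matters because we can test membership only in cyclic subgroups of $G$.

\begin{lemma}\label{lem:thin}
Let $W$ be a piece for the action on $T$. The stabilizers in $W$ of the points of its subtree are thin.
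\end{lemma}

\begin{proof}
They are virtually cyclic modulo the kernel $K$. So we may assume $K\ne1$, and we show that $W_x$ is virtually cyclic for all $x\in Y$. Choose a segment $\sigma$ of positive real length over the interior of a basic arc of the subtree, given by a $G$-reduced word. If $\delta=0$ on $K$, then $K=\langle a\rangle$, and we shorten $\sigma$ so that it contains no window of $a$.

By Lemma~\ref{lem:overlap}, any two $W$-translates of $\sigma$ are joined by a sequence of translates in which neighbours share a non-degenerate subsegment. Let $\mathcal D$ be the set of directions at $x$ behind which some translate has a point. The group $W_x$ permutes $\mathcal D$, so we are done if $|\mathcal D|\le2$. Call two directions adjacent if a translate of $\sigma$ passes through $x$ along them. This makes $\mathcal D$ a connected graph.

If $\delta(z)\ne0$ for some $z\in K$, then all translates lie on axes of $z$. Those through $x$ use the directions towards $zx$ and $z^{-1}x$, so $|\mathcal D|\le2$. Otherwise each translate through $x$ traces a bi-infinite simple path in the Cayley graph of the coset $x$, and $a$ shifts this path. Two translates with a common direction give paths with a common ray, which are therefore equal. By connectedness there is only one such path. The group $W_x$ preserves it and acts freely on its vertices, so it is virtually cyclic.
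\end{proof}

\begin{theorem}\label{thm:structure}
Let $L$ be well-founded and $H\le E_L$ finitely generated. Then finitely many successive splittings, with finitely generated vertex groups and thin edge groups, reduce $H$ to abelian groups, pieces, and subgroups of conjugates of $G$.
\end{theorem}

\begin{proof}
Replace $L$ by the convex subgroup generated by the lengths of the generators. If it is trivial, then $H\le G$. Otherwise it has a largest proper convex subgroup $C$, and we use induction.

In the dense case we first apply Lemma~\ref{lem:tame}. Then the chain condition holds for the empty family. Indeed, along nested basic arcs the kernels of $\delta$ are cyclic and become constant by Lemma~\ref{lem:wild}. If $\delta\ne0$ on one of the stabilizers, then by \eqref{eq:lambda} all later ones lie in the stabilizer $N\le H$ of one component. Their images under $\delta$ embed in $\lambda(N)$, which is finitely generated and virtually abelian by Corollary~\ref{cor:periods}.

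Apply Proposition~\ref{prop:split} without marks to $T$ and then, in the dense case, to the trees $S_p$. A resulting group is a piece, or stabilizes a wall or a direction of $T$ and is abelian, or preserves a $C$-block, or has a subgroup of index $2$ stabilizing a wall. In the last case it lies in a conjugate of $E_C$ if it fixes a block, and otherwise it is a finitely generated virtually abelian group. Here and below we include these among the abelian groups of the statement. The groups preserving a $C$-block are treated by induction. The edge groups are thin by Lemma~\ref{lem:thin} and the remark after Lemma~\ref{lem:wall}.
\end{proof}

In particular, if $A$ is well-founded and all finitely generated subgroups of $G$ are finitely presented, then the same holds for $\Ext(A,G)$.

\section{Deciding the Word Problem}

We begin with necessity, following the idea of \cite{DM}.

\begin{theorem}\label{thm:necessary}
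Let $G$ be finitely generated and $A\ne\Z$. If all finitely generated subgroups of $\Ext(A,G)$ have a decidable Word Problem, then membership in each cyclic subgroup $\langle v\rangle$ of $G$ is decidable.
\end{theorem}

\begin{proof}
The Word Problem of $G$ is decidable, so we may assume that $v$ has infinite order. Let $w$ be a shortest word representing a conjugate of a non-zero power of $v$. It suffices to decide membership in $\langle w\rangle$. All powers of $w$ are $G$-reduced. Otherwise, after a cyclic permutation of $w$, some non-empty word $w^kp$ is trivial, where $p$ is a proper prefix of $w$. For $k=0$ we could delete $p$ from $w$, and for $k>0$ we could replace $w$ by $p$.

Choose an infinite $\alpha>0$ in $A$. Define a word $u$ on $[1,\alpha]$ by writing $ww\cdots$ on the first coset of $\Z$, $\cdots ww$ on the last one, and $\cdots ww\cdots$ on all others. Then $u$ is $G$-reduced and $wu=uw$. The centralizer of $u$ in $G$ fixes the segment $[G,uG]$ pointwise. So it is a cyclic group containing $w$. Membership in it is decided by the Word Problem of $\langle G,u\rangle$. For a member we find its exponent by search, which decides membership in $\langle w\rangle$.
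\end{proof}

\begin{theorem}\label{thm:decide}
Assume that the Cyclic Membership Problem is decidable in all finitely generated subgroups of $G$. Let $L$ be well-founded and $H\le E_L$ finitely generated. Then membership in each thin subgroup $P\le H$ is decidable.
\end{theorem}

\begin{proof}
We use induction along the splittings of Theorem~\ref{thm:structure}. The case $P=1$ is the Word Problem. We may always replace $P$ by a subgroup of finite index.

If $H$ is conjugate into $G$, then $P$ is virtually cyclic and the hypothesis applies. The virtually abelian case is linear algebra. Let $H$ be a piece with kernel $K$. Then $H/K$ is virtually abelian, or it is hyperbolic and $PK/K$ is virtually cyclic. So we can decide whether the input $h$ lies in $PK$. If it does, we use a finite presentation of $H$ to search for an expression $h=pk$ with $p\in P$ and $k\in K$. Then we test in the abelian group $K$ whether $k\in P\cap K$.

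Now let $H$ be the fundamental group of a finite graph of groups with thin edge groups, and let the claim hold for the vertex groups. We can test membership in the edge groups and rewrite their elements by search. So we can compute reduced forms. This lets us compute the distance by which $h$ moves a given vertex of the Bass--Serre tree. If the distance is zero, we can express $h$ in the generators of that vertex group. This settles the case where $P$ fixes a vertex.

Otherwise $P$ preserves a line, being virtually polycyclic. Up to finite index $P=\langle t\rangle P_0$, where $P_0$ fixes the line pointwise and $t$ translates it. If $h\in t^nP_0$, then $|n|$ is at most the distance by which $h$ moves a vertex of the line. So finitely many tests $t^{-n}h\in P_0$ suffice.
\end{proof}

Cyclic subgroups are thin. Taking $L=\Lambda$ in the two theorems gives our first main result.

\begin{corollary}\label{cor:main}
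Let $G$ be a finitely generated group, and let $A\ne\Z$ be a discretely ordered abelian group whose convex subgroups are well-ordered. The following are equivalent.
\begin{enumerate}[i.)]
\item Membership in each cyclic subgroup of $G$ is decidable.
\item Every finitely generated subgroup of $\Ext(A,G)$ has a decidable Word Problem.
\item In every finitely generated subgroup of $\Ext(A,G)$, membership in each cyclic subgroup is decidable.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:fp}
Let $G$ be as in Theorem~\ref{thm:decide}, and let $A$ be any discretely ordered abelian group. Every finitely presented subgroup of $\Ext(A,G)$ has a decidable Word Problem and a decidable Cyclic Membership Problem.
\end{corollary}

\begin{proof}
The inclusion of the subgroup lifts to some $E_L$ with $L$ finitely generated. The lift is injective, and $L$ has only finitely many convex subgroups.
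\end{proof}

\section{Cyclic decompositions and free actions}

To treat $\cdr(A,\Sigma)$ for arbitrary $A$, we bound the rank of the lengths inside $E_L$ uniformly over all finitely generated $L$. The key is a bound on the number of orbits of branch points.

\subsection{An index inequality}

For a countable group $K$ put $\beta(K)=b_1^{(2)}(K)-1/|K|$, where $b_1^{(2)}$ is the first $L^2$-Betti number. We use the following facts.
\begin{enumerate}[(B1)]
\item If $K$ has $r$ generators, then $\beta(K)\le r-1$. Amenable groups have $b_1^{(2)}=0$. For infinite $2$-orbifold groups $\beta$ is minus the Euler characteristic \cite{Lueck}.
\item For a finite graph of groups whose edge groups have $b_1^{(2)}=0$, the Mayer--Vietoris sequence gives $\beta(K)=\sum_v\beta(K_v)-\sum_e\beta(K_e)$, see \cite{CHK,Lueck}.
\item Let $P\le B$ be infinite. Suppose that for each proper subgroup $B'\ge P$ of $B$ there is $g\in B\setminus B'$ with $gB'g^{-1}\cap B'$ infinite. Then $b_1^{(2)}(B)\le b_1^{(2)}(P)$ \cite[Theorem 5.6]{PT}.
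\end{enumerate}

In this subsection a finitely generated group $K$ acts on an $\R$-tree with torsion-free arc stabilizers, and the chain condition holds for the empty family. Stabilizers of directions are then trivial or infinite abelian. Each point stabilizer $K_p$ is finitely generated, by Proposition~\ref{prop:split} with the mark $(K_p,p)$. An orbit is \emph{free} if its stabilizers are trivial. For an invariant subtree $Z$ and $p\in Z$ put
\[
i_Z(p)=2\beta(K_p)+\#\{\text{free $K_p$-orbits of directions of $Z$ at $p$}\}.
\]
If $Z$ has at least two directions at $p$, then $i_Z(p)\ge0$, because a finite $K_p$ acts freely on them.

\begin{proposition}\label{prop:index}
If the subtree $Z$ is the union of the translates of a finite tree, then $\sum_{p\in Z/K}i_Z(p)\le2\beta(K)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to minimal trees.} The tree $Z$ arises from a fixed point or from the minimal subtree by adding finitely many orbits of arcs. Add the orbit of an arc leading out to a point $x$. The stabilizer of a new point fixes the inward direction, and these stabilizers decrease towards $x$. At each new point other than $x$ there is one orbit of outward directions. So the sum changes in only two ways. It loses $1$ at $x$ if $K_x=1$. It gains $1$ where a new free direction starts at an old point or at a point with infinite stabilizer. The gain occurs at most once, and only if $K_x=1$. For a fixed point the claim is trivial. So we may assume that $Z$ is minimal and non-degenerate.

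\emph{Step 2: $K$ has no free splitting.} Group the arcs with non-trivial stabilizer into the classes generated by overlapping, and let $\cZ$ consist of the closures of their unions. Exposed arcs have trivial stabilizers. So the splittings in Lemma~\ref{lem:plain} are trivial, and $Z$ has a transverse covering as in the proof of Proposition~\ref{prop:split}. Collapse the members of $\cZ$, apply Theorem~\ref{thm:sela} unless the result is a point, and lift the pieces. We obtain a transverse covering of $Z$ by members of $\cZ$ and by subtrees of Seifert or axial type with trivial kernel.

Let $X$ be one of these subtrees, with stabilizer $K_X$. We claim that $\sum i_X\le2\beta(K_X)$, and that $b_1^{(2)}(K_X\cap K_p)=0$ for $p\in X$. For Seifert type the inequality is the Euler--Poincar\'e formula. For axial type both sides vanish.

Let $X\in\cZ$ and $B=K_X\cap K_p$. If $X$ has only one direction at $p$, then $B$ is abelian. Otherwise all its directions at $p$ have infinite abelian stabilizers in $B$. Any two of them are connected by a sequence of arcs through $p$ with infinite stabilizers. Let $P$ be the stabilizer of one direction and $P\le B'<B$. If $B'$ contains the stabilizers of all these directions, any $g\notin B'$ will do in (B3). If not, some $g\notin B'$ in one of them centralizes an infinite subgroup of $B'$. So $b_1^{(2)}(B)=0$. In both cases $i_X(p)\le0$, whereas $\beta(K_X)\ge0$. This proves the claim.

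For a point $p$ lying in several subtrees we have
\[
i_Z(p)=2\beta(K_p)+\sum_X\bigl(i_X(p)-2\beta(K_X\cap K_p)\bigr),
\]
where the sum runs over the $K_p$-orbits of subtrees through $p$. For other points $i_Z=i_X$. Summing and applying (B2) to the skeleton finishes this case.

\emph{Step 3: the general case.} Let $\mathcal B$ be the Bass--Serre tree of a Grushko decomposition. By Steps 1 and 2, the proposition holds for its vertex groups. Fix $x\in Z$ on the axis of a hyperbolic element. For a large finite subtree $\tau\subseteq\mathcal B$ and a vertex or edge $u$ of $\mathcal B$, let $Z_u$ be the convex hull of $\{kx\mid u\in k\tau\}$. For an edge this is a finite tree. For a vertex it is the union of the $K_u$-translates of a finite tree. As $\tau$ grows, each $Z_u$ exhausts $Z$.

A \emph{leaf} over $p$ is a component of the forest $\{u\mid p\in Z_u\}$. If $p$ is an endpoint of some $Z_v$ in a leaf, then this leaf is a translate of the leaf over $x$ containing $\tau$. So for large $\tau$ every leaf has a vertex $v$ such that $Z_v$ has two directions at $p$.

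Let $Q$ be a finite connected subgraph of the quotient of a leaf by its stabilizer, containing such a vertex. It is a graph of groups, with fundamental group $K_Q\le K_p$. Form a second graph of groups. Its vertices are the orbits of directions of $Z_v$ at $p$, and its edges are the directions of $Z_e$ at $p$, for $v,e\in Q$. The fundamental group of each component is a free product which fixes a direction. So it is trivial or infinite abelian. Accordingly, the number of vertices with trivial group minus the number of edges is $1$ or $0$. Let $n_Q$ be the number of components with trivial group. Together with (B2) this gives
\begin{equation}\label{eq:leaf}
2\beta(K_Q)+n_Q=\sum_{v\in Q}i_{Z_v}(p)-\sum_{e\in Q}i_{Z_e}(p).
\end{equation}
The left side is non-negative, since a finite $K_Q$ acts freely on at least two directions.

Up to the action, only finitely many terms $i_{Z_e}(p)$ are non-zero and only finitely many terms $i_{Z_v}(p)$ are negative. Choose graphs $Q$ in finitely many inequivalent leaves so that all these terms occur. The sum of $i_{Z_e}$ over a finite tree is $-2$. Hence the right sides of \eqref{eq:leaf} add up to at most
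\[
\sum_{v\in\mathcal B/K}2\beta(K_v)+2\,\#\{\text{edges of }\mathcal B/K\}=2\beta(K).
\]
Finally, take finitely many inequivalent points $p$, and finitely many free orbits of directions at each. Since $K_p$ is finitely generated, we can choose $\tau$ and the graphs so large that some $Q$ over $p$ has $K_Q=K_p$ and contains these directions. They are counted separately in $n_Q$. So every finite part of $\sum i_Z$ is at most $2\beta(K)$.
\end{proof}

For a $K$-set $\cX$ let $j(K,\cX)$ be $2\beta(K)$ plus the number of free orbits in $\cX$.

\begin{corollary}\label{cor:index}
Let $\cX$ be a $K$-set with torsion-free stabilizers and at least two elements, mapped equivariantly to points and ends of the tree. Let $Z$ be the convex hull of the image. For $p\in Z$ let $\cX_p$ consist of the directions of $Z$ at $p$ and the elements of $\cX$ mapped to $p$. Then $j(K_p,\cX_p)\ge0$ and
\[
\sum_{p\in Z/K}j(K_p,\cX_p)\le j(K,\cX).
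\]
\end{corollary}

\begin{proof}
Non-negativity follows from $|\cX_p|\ge2$. A finite part of the sum is already seen in the hull of finitely many orbits of $\cX$, where ends are replaced by distant points on their rays. Apply Proposition~\ref{prop:index} to this hull, and add the free orbits of $\cX$ mapped to points. Negative terms can remain only at the distant points, and they equal $-1$. If an end comes from an element with non-trivial stabilizer, then its distant point lies on an axis or has infinite stabilizer. So each negative term is paid for by a free orbit of $\cX$ mapped to ends.
\end{proof}

\subsection{The rank of the lengths}

Let $L$ be finitely generated and let $y_0=G\in Y$. Let $K\le E_L$ be a non-trivial group generated by taut elements $s_1,\dots,s_r$. Let $U$ be the union of the $K$-translates of the segments $[y_0,s_iy_0]$. Paths in $U$ are composed of subsegments of these translates. We assume that $K$ acts freely on $U$. A point of $U$ is \emph{singular} if it lies in $Ky_0$ or if $U$ has at least three directions there. At every other point $U$ has exactly two directions.

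\begin{lemma}\label{lem:branch}
Besides $Ky_0$ there are at most $2r-1$ orbits of singular points.
\end{lemma}

\begin{proof}
For a block $b$ meeting $U$, let $\cX_b$ consist of $Ky_0\cap b$ and the boundary walls of $b$ crossed by $U$. Put $j(b)=j(K_b,\cX_b)$. We descend through the finitely many convex subgroups of $L$. Let $C<C'$ be consecutive, and let $b$ be a $C'$-block with $K_b$ finitely generated. In the trees of Section~\ref{sec:trees} for $b$, we consider only the subtrees spanned by $U\cap b$. There $\delta$ embeds the stabilizers of basic arcs in $L$, as $K$ acts freely on $U$. So the assumptions of the previous subsection hold.

Each boundary wall of $b$ determines an end of $T$, and $\cX_b$ spans the image of $U\cap b$. Apply Corollary~\ref{cor:index} to $\cX_b$. In the dense case apply it once more, to each $\cX_p$ and the tree $S_p$. Every wall crossed by $U$ lies on a segment joining two points of $Ky_0$. So for each $C$-block $b'\subseteq b$ meeting $U$, the set obtained at the vertex $b'$ contains $\cX_{b'}$. Thus $K_{b'}$ is finitely generated, $j(b')\ge0$, and $\sum j(b')\le j(b)$, summed over the $K_b$-orbits.

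At the top $j(Y)=2\beta(K)+1\le2r-1$. At the bottom, for $x\notin Ky_0$, the number $j(x)$ is the number of directions of $U$ at $x$ minus $2$.
\end{proof}

\begin{proposition}\label{prop:rank}
The lengths of the taut elements of $K$ span a group of rank at most $3r-1$.
\end{proposition}

\begin{proof}
Consider a path $\sigma_1\cdots\sigma_n$ in $U$ between singular points, whose segments meet at non-singular points. Its \emph{signed length} is $\sum\pm|\sigma_i|$, where the sign changes exactly when the path turns back. Let $L_0\le L$ be generated by all signed lengths. It is free abelian of finite rank. If $k\in K$ is taut, then by folding $[y_0,ky_0]$ is a path in $U$. So $\|k\|\in L_0$.

Cut an arbitrary path between singular points at its singular junctions, and add the signed lengths of the parts in $L_0/2L_0$. This value is unchanged by subdividing a segment, since at most the sign of one element of $L_0$ is affected. It is also unchanged by deleting a backtrack $[x,y][y,x]$ with $|[x,y]|=d$. If $y$ is not singular, the backtrack contributes $d-d$. If $x$ and $y$ are singular, it contributes $2d\in2L_0$. If only $y$ is singular, the two adjacent parts have signed lengths $\pm(a+d)$ and $\pm(b-d)$, and they are replaced by one part of signed length $\pm(a+b)$.

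Closed paths are contracted by such steps. So the value depends only on the endpoints, and we call it $c(x,y)$. The function $c$ is additive and $K$-invariant, and its values generate $L_0/2L_0$. Hence this group is generated by the $r$ elements $c(y_0,s_iy_0)$ and one element $c(y_0,x)$ for each further orbit of singular points. Now apply Lemma~\ref{lem:branch}.
\end{proof}

\begin{theorem}\label{thm:free}
Let $\Lambda$ be any ordered abelian group. Let a group $H$ with $r\ge1$ generators act freely and without inversions on a $\Lambda$-tree $X$, and let $x_0\in X$. Then the lengths $d(x_0,hx_0)$, $h\in H$, span a group of rational rank at most $3r-1$. The group $H$ is $\R^{3r-1}$-free and finitely presented.
\end{theorem}

\begin{proof}
We pass to words as in \cite{Chi05}. Let $G$ be free on the set of $H$-orbits of directions of $X$, and let $A=\Z\times\Lambda$, with $\Z$ convex. For $x,y\in X$ define a word $w(x,y)$ of length $(0,d(x,y))$ as follows. Let $p\in[x,y]$ have distance $t$ from $x$. For $n\ge1$, the letter at $(n,t)$ is the orbit of the direction at $p$ towards $y$. For $n\le0$, it is the inverse of the orbit of the direction at $p$ towards $x$.

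The word is freely reduced, because the action is free. We have $w(y,x)=\ov{w(x,y)}$, and $w(x,z)=w(x,y)w(y,z)$ for $y\in[x,z]$. By considering tripods, the last equation holds in $\Ext(A,G)$ for all $y$. So $h\mapsto w(x_0,hx_0)$ embeds $H$ in $\Ext(A,G)$, and $x\mapsto w(x_0,x)G$ is an equivariant injection taking segments to segments.

We may assume $H\ne1$. Take $h_1,\dots,h_m\in H$ and express them in the generators. The corresponding equations between words hold in some $E_L$ with $L$ finitely generated. Let $K\le E_L$ be generated by the words of the $r$ generators. The natural map to $E_\Lambda/G$ sends $U$ into the image of $X$. The homomorphism $E_L\to E_\Lambda$ is injective on conjugates of $G$, so $K$ acts freely on $U$. By Proposition~\ref{prop:rank}, the lengths of $h_1,\dots,h_m$ span a group of rank at most $3r-1$. This proves the first claim.

By Hahn's embedding theorem, the rational span of the lengths embeds in the lexicographically ordered group $\R^{3r-1}$. So $H$ has a free Lyndon length function with values in this group, and is $\R^{3r-1}$-free \cite{Chi01}. Finitely generated $\R^n$-free groups are finitely presented \cite{Gui04}.
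\end{proof}

The bound on the rank is attained. Take a graph of rank $r$ whose base point has valence one and whose other vertices have valence three, and give its $3r-1$ edges rationally independent real lengths.

\begin{corollary}
For every discretely ordered abelian group $A$, every finitely generated subgroup of $\cdr(A,\Sigma)$ is finitely presented and has a decidable Word Problem and a decidable Cyclic Membership Problem.
\end{corollary}

\begin{proof}
The subgroup is $A$-free by \cite{MRS}, so it is finitely presented by Theorem~\ref{thm:free}. It embeds in $\Ext(A,F(\Sigma))$ by Proposition~\ref{prop:confluent}. Apply Corollary~\ref{cor:fp}.
\end{proof}

\end{document}
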